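# Subexponential growth and the sharp decay of the radius of analyticity for the cubic Szegő equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sobolev norms of smooth solutions of the cubic Szegő equation on the circle grow at most exponentially, and the radius of analyticity of analytic solutions shrinks at most exponentially. Whether these bounds are optimal has been an open question. We show that no solution attains either rate, and we identify the true rates. For data in $H^s$, $s>1/2$, the $H^s$ norm is at most $\exp(o(t^{1/(2s+1)}))$, and the exponent $1/(2s+1)$ is generically attained. For data analytic in a strip of half-width $\sigma$, the radius of analyticity is at least $t^{-C}\exp(-(\log t)^2/(4\sigma))$, and the constant $1/(4\sigma)$ is generically attained.

## 1. Introduction

Let $\mathbb T$ be the unit circle with normalized measure, $L^2_+$ the Hardy space, and $\Pi:L^2\to L^2_+$ the orthogonal projection. The cubic Szegő equation
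$$i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0,\tag{1}$$
was introduced by Gérard and Grellier [2] as a model of non-dispersive Hamiltonian dynamics. We use the norms
$$\|u\|_{H^s}^2=\sum_{n\ge0}(1+n)^{2s}|\hat u(n)|^2,\qquad \|u\|_{G_\sigma}=\sum_{n\ge0}e^{\sigma n}|\hat u(n)|,$$
and write $H^s_+$ and $G_\sigma$ for the corresponding subspaces of $L^2_+$. The Wiener algebra is $W=G_0$. The radius of analyticity $\rho(u)$ is the supremum of the $\tau$ such that $u$ is holomorphic in $|z|<e^\tau$. A property is *generic* if it holds on a dense $G_\delta$ set.

### Previous results

- Gérard and Grellier [2] proved $\|u(t)\|_{H^s}\le Ce^{C|t|}$ for $s>1$.
- Gérard, Guo and Titi [7] proved $\rho(u(t))\ge\sigma e^{-\lambda|t|}$ for $u_0\in G_\sigma$, and raised the question of optimality.
- Gérard and Grellier [5] proved that generic $C^\infty$ solutions grow faster than every power of $t$ along a sequence of times. They wrote: "The exponential rate is expected to be optimal but the question remains open" [5, Remark 1]. See also [1].
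- The radius of analyticity is bounded below for rational data [4] and on certain special infinite-dimensional tori [6]. We know of no earlier example of an analytic solution of (1) whose radius is not bounded below.

Exponential growth does occur for closely related equations: a linear perturbation of (1) (Xu [12]), a quadratic Szegő equation (Thirouin [11]), a truncation of (1) (Biasi–Evnin [1]), and the defocusing half-wave equation for $1/2<s<3/2$ (Chen [13]).

### New results

**Theorem A (Sobolev data).** *Let $s>1/2$.*

*(a) For every $u_0\in H^s_+$,*
$$\|u(t)\|_{H^s}\le\exp\big(o(|t|^{1/(2s+1)})\big)\qquad(|t|\to\infty).$$

*(b) Let $\omega(t)\to0$ as $t\to\infty$. For generic $u_0\in H^s_+$ there are times $t_n\to\infty$ with*
$$\|u(t_n)\|_{H^s}\ge\exp\Big(\omega(t_n)\frac{t_n^{1/(2s+1)}}{\log t_n}\Big).$$

Thus the exponent $1/(2s+1)$ is sharp. A factor $\log t$ remains between (a) and (b).

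**Theorem B (smooth data).** *For every $u_0\in C^\infty_+$, every $s$ and every $\varepsilon>0$, we have $\|u(t)\|_{H^s}\le C\exp(|t|^\varepsilon)$. Conversely, let $\omega(t)\to0$. For generic $u_0\in C^\infty_+$ there are times $t_n\to\infty$ such that, for each $s>1/2$ and all large $n$,*
$$\|u(t_n)\|_{H^s}\ge\exp\big(t_n^{\omega(t_n)}\big).$$

**Theorem C (analytic data).** *Let $\sigma>0$.*

*(a) For every $u_0\in G_\sigma$ and $s>1/2$ there is $C$ such that, for $|t|\ge2$,*
$$\rho(u(t))\ge|t|^{-C}\exp\Big(-\frac{\log^2|t|}{4\sigma}\Big),\qquad \|u(t)\|_{H^s}\le|t|^{C}\exp\Big(\frac{2s-1}{8\sigma}\log^2|t|\Big).$$

*(b) For generic $u_0\in G_\sigma$ and all $s>1/2$,*
$$\limsup_{t\to\infty}\frac{\log(1/\rho(u(t)))}{\log^2t}=\frac1{4\sigma},\qquad\limsup_{t\to\infty}\frac{\log\|u(t)\|_{H^s}}{\log^2t}=\frac{2s-1}{8\sigma}.$$

For the upper bounds (§3–4), we rewrite the Lax pair as a $2\times2$ linear ODE at each point of the circle. We estimate its fundamental matrix by the maximum principle in the spectral parameter.

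For the lower bounds (§5–7), we use the idea from [5] that nearly equal singular values of the Hankel operator cause growth. The main new difficulty is to let the number of these singular values tend to infinity while keeping sharp control of the initial datum.

## 2. Known facts

The Hankel operator $H=H_u$ is the antilinear operator $Hh=\Pi(u\bar h)$ on $L^2_+$. It satisfies $(Hf|g)=(u|fg)$. Let $\mu_1\ge\mu_2\ge\dots$ be its singular values. Then $\sum\mu_j^2=\|u\|_{H^{1/2}}^2$, and the closure of its range has an orthonormal basis $(f_j)$ with $Hf_j=\mu_jf_j$. Put $\mathcal Th=\Pi(|u|^2h)$.

**(F1) Lax pair** ([2], [5, Ch. 2]). For $s>1/2$, equation (1) defines a continuous global flow on $H^s_+$. One has $H_{u(t)}=U(t)H_{u_0}U(t)^*$, where $U$ is unitary, $U(0)=1$ and $i\dot U=(\mathcal T-\frac12H^2)U$. In particular the $\mu_j$ are conserved.

**(F2) Schatten norms.** For $1<r<\infty$, the quantity $(\sum\mu_j^r)^{1/r}$ is equivalent to the Besov norm $\|u\|_{B^{1/r}_{r,r}}$ (Peller [10]). Also $\|u\|_W\le2\sum\mu_j$ [7].

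**(F3) Inverse spectral formula** ([3], [5, Theorem 2 and §2.1]). Consider irreducible fractions $P/Q$, where $Q(0)=1$ and $Q$ has no zero in $|z|\le1$. The manifold $\mathcal V(2n)$ consists of those with $\deg P\le n-1$ and $\deg Q=n$. The manifold $\mathcal V(2n-1)$ consists of those with $\deg P=n-1$ and $\deg Q\le n-1$.

*Spectral data* are numbers $a_1>b_1>\dots>a_n>b_n\ge0$ together with phases $\alpha_j,\beta_k\in\mathbb T$. The matrix
$$\mathscr C(z)_{jk}=\frac{a_j\bar\alpha_j-b_k\beta_kz}{a_j^2-b_k^2}$$
is invertible for $|z|\le1$. Define
$$u(z)=\sum_kh_k,\qquad\text{where }\ \mathscr C(z)h=\mathbf 1=(1,\dots,1)^{\mathsf T}.\tag{2}$$
Then $u\in\mathcal V(2n)$ if $b_n>0$, and $u\in\mathcal V(2n-1)$ if $b_n=0$. The operator $H_u$ has rank $n$, and its nonzero singular values are the $a_j$. The flow of (1) fixes $a_j,b_k$ and acts by
$$\alpha_j(t)=e^{-ia_j^2t}\alpha_j,\qquad\beta_k(t)=e^{ib_k^2t}\beta_k.\tag{3}$$
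The functions (2) with $b_n=0$ are dense in $\mathcal V(2n-1)$ [2, 3].

## 3. The transfer matrix

Fix $s>1/2$ and a nonzero solution in $H^s_+$. For $z\in\mathbb T$ and $\mu\in\mathbb C$, define $M(t,z,\mu)$ by
$$i\partial_tM=\mathcal AM,\qquad M(0)=1,\qquad\mathcal A=\begin{pmatrix}|u|^2+\mu^2/2&-\mu u\\ \mu\bar u&-|u|^2-\mu^2/2\end{pmatrix},$$
where $u=u(t,z)$. The matrix $M$ is entire in $\mu$. Set
$$\mathcal M(T)=\sup\{\|M(t,z,\mu)\|:\ |t|\le T,\ z\in\mathbb T,\ 0\le\mu\le\mu_1\}\ge1 .$$

For $f\in L^2_+$, the function $\bar uf-\overline{Hf}=\overline{(1-\Pi)(u\bar f)}$ lies in $L^2_+$. So does its product with $u$, which therefore equals its own projection. This gives
$$\mathcal Tf=H^2f+|u|^2f-u\overline{Hf}.\tag{4}$$
Let $f_j(t)=U(t)f_j(0)$. By (F1) and (4),
$$i\dot f_j=(|u|^2+\mu_j^2/2)f_j-\mu_ju\bar f_j .$$
Thus $(f_j,\bar f_j)^{\mathsf T}$ is propagated by $M(t,z,\mu_j)$, and
$$|f_j(t,z)|\le\mathcal M(T)\,|f_j(0,z)|\qquad\text{for }|t|\le T\text{ and a.e. }z.\tag{5}$$

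To estimate $M$, we express it through the resolvent of $H^2$. Let $\mathrm{sp}=\{0\}\cup\{\mu_j^2\}$. For $\mu^2\notin\mathrm{sp}$, put
$$p=\mu^2(\mu^2-H^2)^{-1}1,\qquad q=\mu(\mu^2-H^2)^{-1}u,\qquad J=(p|1),\qquad\Psi=\begin{pmatrix}p&q\\ q^\#&p^\#\end{pmatrix},$$
where $p^\#(z,\mu)=\overline{p(z,\bar\mu)}$, and likewise for $q$. Note that $p$ is even and $q$ is odd in $\mu$.

**Lemma 1.** *The functions $p,q$ are holomorphic in $\mu$ with values in $W$. If $X\ge2+\|u\|_{H^s}$, then*
$$\|p\|_W+\|q\|_W\le C\Big(1+\frac X{|\mu|}\Big)^{C}\frac{|\mu|^2}{\operatorname{dist}(\mu^2,\mathrm{sp})},\qquad C=C(s).\tag{6}$$
*Moreover, for every $z\in\mathbb T$,*
$$\det\Psi=J,\qquad M(t)\Psi(0)=\Psi(t)\operatorname{diag}\big(e^{-it\mu^2/2},e^{it\mu^2/2}\big).\tag{7}$$

*Proof.* Since $\|H_u\|_{W\to W}\le\|u\|_W$, approximation of $u$ by polynomials shows that $H$ is compact on $W$. Hence $\mu^2-H^2$, being injective, is invertible on $W$. For $K\ge1$,
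$$\|Hh\|_W\le\sum_m|\hat h(m)|\sum_{n\ge m}|\hat u(n)|\le CX\big(K^{1/2}\|h\|_{L^2}+K^{1/2-s}\|h\|_W\big).$$
Each of $p,q$ solves $h=g+\mu^{-2}H^2h$, with $g=1$ or $g=u/\mu$. Taking $K^{s-1/2}=C'(1+X/|\mu|)^2$ with $C'$ large, we absorb the $W$ norm on the right and get
$$\|h\|_W\le2\|g\|_W+C(1+X/|\mu|)^C\|h\|_{L^2}.$$
The spectral theorem now gives (6).

By analytic continuation it suffices to prove (7) for real $\mu$. Then $Hp=\mu q$ and $Hq=\mu(p-1)$. For $n\ge0$,
$$(p|z^np)=(1|z^np)+\mu^{-1}(u|z^npq),\qquad(q|z^nq)=\mu^{-1}(u|z^npq).$$
So the real function $|p|^2-|q|^2$ has mean $J$ and no positive Fourier modes. It therefore equals $J$.

Next, $i\partial_t(H^2)=[\mathcal T,H^2]$, $\mathcal T1=H^21$ and $i\dot u=\mathcal Tu$. These give $i\dot p=\mathcal Tp-H^2p$ and $i\dot q=\mathcal Tq$. By (4),
$$i\dot p=|u|^2p-\mu u\bar q,\qquad i\dot q=(|u|^2+\mu^2)q-\mu u\bar p.$$
Thus the two columns of $\Psi$ solve $i\dot y=(\mathcal A-\mu^2/2)y$ and $i\dot y=(\mathcal A+\mu^2/2)y$ respectively. ∎

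The identity $|p|^2-|q|^2=\mathrm{const}$ is familiar from Adamyan–Arov–Krein theory (see [10]). We use its continuation to imaginary $\mu$. There $p^\#=\bar p$, $q^\#=-\bar q$ and $0<J\le1$, so
$$|p|^2+|q|^2\le1\qquad(\mu\in i\mathbb R\setminus\{0\}).\tag{8}$$

**Lemma 2.** *Let $0<r\le1$, $\operatorname{Re}\mu\ge0$, $|\mu|\ge2r$ and $\mu^2\notin\mathrm{sp}$. Then, on $\mathbb T$,*
$$\log\max(|p|,|q|)\le\sum_{\mu_j>r}\log\Big|\frac{\mu+\mu_j}{\mu-\mu_j}\Big|+C(s)\frac r{|\mu|}\log\frac Xr .$$

*Proof.* At most $X^2/r^2$ singular values exceed $r$. Choose $r'\in(r,2r)$ at distance at least $cr^3/X^2$ from all the $\mu_j$. By (6), $|p|,|q|\le(X/r)^C$ on $|\mu|=r'$.

Fix $z$, and multiply $p$ or $q$ by $\prod_{\mu_j>r'}(\mu-\mu_j)/(\mu+\mu_j)$. By (6), the product is bounded and holomorphic in $\{\operatorname{Re}\mu>0,\ |\mu|>r'\}$. Its modulus is at most $(X/r)^C$ on the semicircle, and at most $1$ on the rest of the boundary by (8). The harmonic measure of the semicircle is
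$$\frac2\pi\arg\frac{\mu+ir'}{\mu-ir'}\le\frac{4r'}{\pi|\mu|}.$$
The two-constants theorem proves the claim, since the terms with $r<\mu_j\le r'$ are nonnegative. ∎

**Proposition 3.** *Let $T\ge2$, $X=2+\sup_{|t|\le T}\|u(t)\|_{H^s}$, $1/T\le\eta\le1$ and $0<\theta\le1/2$. Put*
$$\Gamma_\eta=\{\mu:\ \operatorname{Re}\mu\ge0,\ \operatorname{dist}(\mu^2,[0,\mu_1^2])=\eta\}.$$
*Then, with $C=C(s,u_0)$,*
$$\log\mathcal M(T)\le\frac{T\eta}2+\sup_{\mu\in\Gamma_\eta}\ \sum_{\mu_j>\theta\sqrt\eta}\log\Big|\frac{\mu+\mu_j}{\mu-\mu_j}\Big|+C\theta\log X+C\log T.\tag{9}$$

*Proof.* By the maximum principle it suffices to bound $M$ on $\Gamma_\eta\cup(-\Gamma_\eta)$. There $\sqrt\eta\le|\mu|\le C$ and $|\operatorname{Im}\mu^2|\le\eta$.

We have $J=\mu^2\int(\mu^2-x)^{-1}d\nu(x)$ for a probability measure $\nu$ on $[0,\mu_1^2]$. By convexity of this interval, there is $\zeta\in\mathbb T$ with $\operatorname{Re}\big(\bar\zeta(\mu^2-x)\big)\ge\eta$ on it. Hence $\operatorname{Re}\big(\zeta/(\mu^2-x)\big)\ge c\eta$, and $|J|\ge c\eta^2$. Together with (6) at time $0$, this gives $\|\Psi(0)^{-1}\|\le T^C$.

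Now use (7), and bound the entries of $\Psi(t)$ by Lemma 2 with $r=\theta\sqrt\eta$. ∎

## 4. Proof of the upper bounds

In this section constants may depend on $s$, $\sigma$ and $u_0$, and $|t|\le T$ with $T\geq 2$. We write $\mathcal M=\mathcal M(T)$.

### 4.1 From eigenfunctions to regularity

Let $F=zu$. The integral kernel of $H$ is
$$\sum_{k,l\ge0}\hat u(k+l)z^k\zeta^l=\frac{F(z)-F(\zeta)}{z-\zeta}=\sum_j\mu_jf_j(z)f_j(\zeta).$$
Therefore, for a.e. $z$,
$$\mathcal D(t,z):=\int_{\mathbb T}\frac{|F(z)-F(\zeta)|^2}{|z-\zeta|^2}\frac{|d\zeta|}{2\pi}=\sum_j\mu_j^2|f_j(t,z)|^2 .$$
By (5), $\mathcal D(t,z)\le\mathcal M^2\,\mathcal D(0,z)$.

Write $\Delta_hF(z)=F(e^{ih}z)-F(z)$. Average the inequality
$$|\Delta_hF(z)|\le|F(z)-F(\zeta)|+|F(e^{ih}z)-F(\zeta)|$$
over $\zeta$ in the arc from $z$ to $e^{ih}z$. Cauchy–Schwarz bounds the result by $C|h|^{1/2}\big(\mathcal D(t,z)^{1/2}+\mathcal D(t,e^{ih}z)^{1/2}\big)$. Hence
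$$\|\Delta_hF(t)\|_{L^r}\le C\mathcal M\,|h|^{1/2}\,\|\mathcal D(0)^{1/2}\|_{L^r},\qquad2\le r\le\infty.\tag{10}$$

A polynomial of degree less than $n$ has a Hankel operator of rank at most $n$. Thus
$$n\mu_{2n}^2\le\sum_{j>n}\mu_j^2\le\sum_{k\ge n}(k+1)|\hat u_0(k)|^2=o(n^{1-2s}),$$
and so
$$\mu_j=o(j^{-s}).\tag{11}$$

**Lemma 4.** *With $X$ as in Proposition 3, $\log X\le C(\log\mathcal M+\log T)$.*

*Proof.* Choose $2<r<\infty$ whose conjugate exponent satisfies $1/r'<s$. Sobolev embedding gives
$$\|\Delta_hF(0)\|_{L^r}\le C\|\Delta_hF(0)\|_{H^{1/2-1/r}}\le C|h|^{1/2+\varepsilon}$$
for some $\varepsilon>0$. By Minkowski's inequality, $\mathcal D(0)\in L^{r/2}$.

By (11) and (F2), $\|\Delta_hF(t)\|_{L^{r'}}\le C|h|^{1/r'}$ uniformly in $t$. Hölder's inequality and (10) give $\|\Delta_hF(t)\|_{L^2}^2\le C\mathcal M|h|^{1/2+1/r'}$. Since $1/r'>1/2$, there is $s_0\in(1/2,1)$ with
$$\|u(t)\|_{H^{s_0}}^2\le C\mathcal M .$$

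Put $m_k=(1+k)^{2s}$ and $u_k=\hat u(t,k)$. Symmetrization gives
$$\frac d{dt}\|u\|_{H^s}^2=\frac12\operatorname{Im}\sum_{k_1+k_3=k_2+k_4}(m_{k_2}+m_{k_4}-m_{k_1}-m_{k_3})\,u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}.$$
In estimating the sum we may assume $k_1\ge k_2\ge k_4\ge k_3\ge0$, so that $k_2\ge k_1/2$ and $k_1-k_2\le k_4$. Fix $0<\gamma<s_0-1/2$. The multiplier is at most
$$C(1+k_1)^{2s-1}(1+k_4)\le C(1+k_1)^{s-\gamma/2}(1+k_2)^{s-\gamma/2}(1+k_4)^\gamma .$$
Young's inequality, and interpolation with the bounded $L^2$ norm, yield
$$\Big|\frac d{dt}\|u\|_{H^s}^2\Big|\le C\|u\|_{H^{s_0}}^2\|u\|_{H^{s-\gamma/2}}^2\le C\mathcal M\|u\|_{H^s}^{2-\gamma/s}.$$
Hence $X\le C(T\mathcal M)^{s/\gamma}$. ∎

### 4.2 Proof of Theorem A(a)

For $\mu\in\Gamma_\eta$,
$$\Big|\frac{\mu+\mu_j}{\mu-\mu_j}\Big|\le\Big(1+\frac{2\mu_j}{\sqrt\eta}\Big)^2.$$
This is immediate if $|\mu-\mu_j|\ge\sqrt\eta$. Otherwise, write the left side as $|\mu+\mu_j|^2/|\mu^2-\mu_j^2|$.

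Let $n(x)=\#\{j:\mu_j>x\}$. By (11), $x^{1/s}n(x)$ is bounded and tends to $0$ as $x\to0$. For fixed $\theta$, the sum in (9) is therefore at most
$$C\sum_{i\ge0}(i+1)\,n(2^i\theta\sqrt\eta)=o(\eta^{-1/(2s)})\qquad(\eta\to0),$$
by dominated convergence.

Insert (9) in Lemma 4, and fix $\theta$ small enough to absorb the term $C\theta\log X$. We obtain
$$\log X\le CT\eta+o(\eta^{-1/(2s)})+C\log T .$$
Taking $\eta=\varepsilon T^{-2s/(2s+1)}$ gives $\limsup_{T\to\infty}T^{-1/(2s+1)}\log X\le C\varepsilon$ for every $\varepsilon>0$. ∎

The upper bound in Theorem B follows by taking $s$ large.

### 4.3 Proof of Theorem C(a)

Let $u_0\in G_\sigma$. Polynomial approximation gives $\mu_j\le Ce^{-\sigma j}$. In (9), take $\eta=1/T$ and let $\theta\to0$.

For $\mu\in\Gamma_{1/T}$ write $|\mu|=e^{-\ell}$, so that $-C\le\ell\le\frac12\log T$. Every factor $|\mu+\mu_j|/|\mu-\mu_j|$ is at most $9|\mu|^2T$. Indeed, it is at most $3$ if $\mu_j\ge2|\mu|$, and in all cases it is at most $T|\mu+\mu_j|^2$.

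There is $j_0\le\ell/\sigma+C$ such that $\mu_j\le\frac12|\mu|e^{-\sigma(j-j_0)}$ for $j>j_0$. These indices contribute $O(1)$. The whole sum in (9) is thus at most $\ell(\log T-2\ell)/\sigma+C\log T$. Maximizing in $\ell$ gives
$$\mathcal M(T)\le T^C\exp\Big(\frac{\log^2T}{8\sigma}\Big).\tag{12}$$
By (F2), and by (10) with $r=\infty$,
$$\|u(t)\|_{L^\infty}\le C,\qquad\|u(t)\|_{C^{1/2}}\le C\mathcal M.\tag{13}$$

We now continue $u$ outside the disc. The functions $a=\bar u$ and $g=(1-\Pi)(|u|^2u)$ extend holomorphically to $|z|>1$. On $\mathbb T$, equation (1) is the Riccati equation $i\dot u=au^2-g$. For $1\le|z|\le e^\sigma$, solve the linear system
$$i\dot y_1=-gy_2,\qquad i\dot y_2=-ay_1,\qquad(y_1,y_2)|_{t=0}=(u_0(z),1).$$
The pair $(y_1,y_2)$ never vanishes. It is continuous on the annulus and holomorphic in its interior. On $\mathbb T$, uniqueness gives $y_2=\exp(i\int_0^t|u|^2)$ and $y_1=uy_2$.

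By Morera's theorem, $y=y_1/y_2$ continues $u(t)$ meromorphically to $|z|<e^\sigma$. Its poles are the zeros of $y_2$, and $i\dot y=ay^2-g$. Since $y_2$ depends continuously on $u_0\in G_\sigma$, Hurwitz's theorem gives a fact needed later:
$$\{u_0\in G_\sigma:\ \rho(u(t))<\tau\}\ \text{ is open, for all }t\text{ and all }\tau\le\sigma.\tag{14}$$

Let $1\le|z|\le e^\tau$ with $\tau\le\sigma/2$. By (13) and the boundedness of $\Pi$ on $C^{1/2}$, the values of $a$, $g$ and $u_0$ at $z$ and at $z/|z|$ differ by at most $\kappa=C\mathcal M\tau^{1/2}$. Put $d=y(t,z)-u(t,z/|z|)$. As long as $|d|\le1$,
$$i\dot d=2|u(t,z/|z|)|^2d+O(|d|^2+\kappa),\qquad|d(0)|\le\kappa .$$
The linear term does not change $|d|$. A continuity argument gives $|d|\le CT\kappa<1$ on $[-T,T]$, provided $T^2\kappa$ is small enough.

Thus $u(t)$ is holomorphic and bounded by $C$ in $|z|\le e^\tau$, where $\tau=c\,T^{-4}\mathcal M^{-2}$. With (12), this proves the bound on $\rho$.

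Finally, $|\hat u(t,n)|\le Ce^{-\tau n}$. Split the $H^s$ norm at frequency $K=C\tau^{-1}\log(1/\tau)$, and use the conserved $H^{1/2}$ norm below $K$. This gives $\|u(t)\|_{H^s}\le CK^{s-1/2}$, which is the second bound. ∎

## 5. Focusing a cluster of singular values

### 5.1 Aligned phases produce a pole near the circle

**Lemma 5.** *Let $u$ be given by (2), with $b_n>0$, all $\alpha_j=\alpha$ and all $\beta_k=\bar\alpha$. Put*
$$x_k=\prod_j\Big|\frac{a_j+b_k}{a_j-b_k}\Big|\prod_{l\ne k}\Big|\frac{b_l+b_k}{b_l-b_k}\Big| .$$
*If $4n/\max_kx_k\le\tau_*\le1$, then $\rho(u)\le\tau_*$, and $\|u\|_{H^s}\ge c_sa_n\tau_*^{1/2-s}$ for $1/2<s<1$.*

*Proof.* Multiplying $u$ by $\bar\alpha$, we may assume $\alpha=1$. Then $2\mathscr C(z)=(1-z)E_-+(1+z)E_+$, with the invertible Cauchy matrices $E_\pm=\big(1/(a_j\pm b_k)\big)$.

The denominator $Q$ of $u$ has degree $n$ and divides $\det\mathscr C$, so the two are proportional. The poles of $u$ are therefore the points $1+2/(\lambda-1)$, where $\lambda$ runs over the eigenvalues of $E_+^{-1}E_-$.

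Let $\phi(x)=\prod_j(x-a_j)/(x+b_j)$, and expand in partial fractions:
$$\frac{\phi(x)}{\phi(b_k)(x-b_k)}=\frac1{x-b_k}-\sum_l\frac{Y_{lk}}{x+b_l}.$$
Setting $x=a_j$ shows that $Y=E_+^{-1}E_-$. The residue at $-b_k$ gives
$$Y_{kk}=\prod_j\frac{a_j+b_k}{a_j-b_k}\prod_{l\ne k}\frac{b_l+b_k}{b_l-b_k}=x_k,$$
because exactly $2(n-k)$ factors are negative. So $\operatorname{tr}Y=\sum x_k$, and some eigenvalue has modulus at least $4/\tau_*$. The corresponding pole $z_0$ satisfies $\tau:=\log|z_0|\le\tau_*$.

The range of $H_u$ is contained in $\{P/Q:\deg P<n\}$, and equals it by dimension. So it contains $f=(1-z/z_0)^{-1}$, and
$$\frac{a_n}{\sqrt{2\tau}}\le\|H_uf\|_{L^2}\le\sum_{k\ge0}e^{-\tau k}\|H_uz^k\|_{L^2}\le\|u\|_{H^s}\sum_{k\ge0}\frac{e^{-\tau k}}{(1+k)^s}\le C_s\tau^{s-1}\|u\|_{H^s}.\qquad∎$$

### 5.2 Patterns

A *pattern* of size $N$ is a list of real numbers
$$\eta_0<\xi_1<\eta_1<\dots<\xi_{N-1}<\eta_{N-1}.$$
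Its *width* is $\Omega=\eta_{N-1}-\eta_0$. Define $w_k>0$ and unit vectors $e_j\in\mathbb R^N$ by
$$\frac{\prod_j(x-\xi_j)}{\prod_k(x-\eta_k)}=\sum_k\frac{w_k^2}{x-\eta_k},\qquad e_j=\nu_j\Big(\frac{w_k}{\xi_j-\eta_k}\Big)_k,\quad\nu_j>0.\tag{15}$$
Then $\|w\|=1$ and $e_j\perp w$. Also, $e_j$ is an eigenvector, with eigenvalue $\xi_j$, of the compression of $\operatorname{diag}(\eta_k)$ to $w^\perp$. So $w,e_1,\dots,e_{N-1}$ is an orthonormal basis. It is unchanged when the pattern is translated or dilated.

For $0\le\varepsilon\le1$, set
$$A_j=\Big(1+\varepsilon\frac{\xi_j-\eta_0}\Omega\Big)^{1/2},\qquad B_k=\Big(1+\varepsilon\frac{\eta_k-\eta_0}\Omega\Big)^{1/2},$$
$$B=\operatorname{diag}(B_k),\qquad V=\operatorname{diag}(e^{-i\eta_k}),\qquad\Sigma_\varepsilon=B\sum_j\frac{e^{i\xi_j}}{A_j}\,e_je_j^{\mathsf T}\,V .$$
We have $(A_j^2-B^2)e_j=\nu_j'w$, where $\nu_j'=\varepsilon\nu_j/\Omega$. Consequently $\sum\nu_j'^2\le\|B^2w\|^2\le4$, and the vectors $Be_j/A_j$ are orthonormal. Hence $\Sigma_\varepsilon$ is a contraction, with
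$$\|\Sigma_\varepsilon y\|^2=\|y\|^2-|\ell(y)|^2,\qquad\ell(y):=w^{\mathsf T}Vy.\tag{16}$$

### 5.3 Attaching a pattern to a background

Fix $R_0\ge2$. A *background* is a function $v$ given by (2), with data $a_1>b_1>\dots>a_m>b_m=0$, whose matrix $\mathscr C_v(z)$ is invertible for $|z|\le R_0$.

Every polynomial is a uniform limit of backgrounds on $|z|\le R_0$. Indeed, a polynomial of degree $m-1$ lies in $\mathcal V(2m-1)$. By (F3), it is a limit of functions $P/Q$ of the form (2) with $\deg Q=m-1$ and $Q\to1$. For these, $\det\mathscr C$ has degree at most $m-1$ and is divisible by $Q$, so it is proportional to $Q$.

Let $0<\varepsilon\le1$, and let $\delta>0$ be small. To *attach* a pattern to $v$, we replace the value $b_m=0$ by the following cluster:

- the $b$-values $\delta B_k$, with phases $e^{-i\eta_k}$;
- the $a$-values $\delta A_j$, with phases $e^{i\xi_j}$.

Let $u_0$ be the function given by (2) for the new spectral data. Write $\mathcal R(z)=(1-z\Sigma_\varepsilon)^{-1}$.

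**Lemma 6.** *The following hold with constants independent of the pattern, $N$, $\varepsilon$ and $\delta$. The constants are uniform under small changes of the positive singular values of $v$.*

*(i) If $1\le R\le R_0$, $\|\mathcal R(z)\|\le\Lambda$ for $|z|\le R$, and $\delta\Lambda\le c$, then $u_0$ is holomorphic in $|z|\le R$ and $|u_0-v|\le C\delta\Lambda$ there.*

*(ii) If $\|\mathcal R(z)\|\le\Lambda$ for $|z|\le1$ and $\delta^2\Lambda\le c$, then $\|u_0-v\|_{H^s}\le C_s\delta\Lambda^s$ for all $s\ge0$.*

*Proof.* In the system (2) for $u_0$, call the background unknowns $g_1,\dots,g_{m-1}$, and write the cluster unknowns as $h_k=w_ky_k/B_k$. Put $g_m=\sum h_k=w^{\mathsf T}B^{-1}y$. Then
$$u_0(z)=\sum_{k\le m}g_k,\qquad\sum|h_k|\le\|y\|,\qquad\sum B_ke^{-i\eta_k}h_k=\ell(y).$$
The rows belonging to $a_1,\dots,a_m$ therefore read
$$\mathscr C_v(z)g=\mathbf 1+O\big(\delta|\ell(y)|+\delta^2\|y\|\big).\tag{17}$$
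The row belonging to $\delta A_j$, multiplied by $\delta\nu_j'$, reads
$$A_je^{-i\xi_j}e_j^{\mathsf T}B^{-1}y-z\,e_j^{\mathsf T}Vy=\nu_j'\,O\big(\delta(1+\|g\|)\big).$$
Expanding $B^{-1}y$ in the basis $w,e_j$, we obtain, in Euclidean norm,
$$(1-z\Sigma_\varepsilon)y=g_mBw+O\big(\delta(1+\|g\|)\big).\tag{18}$$

Define
$$\mathcal E(z,f)=\delta|\ell(\mathcal R(z)f)|+\delta^2\|\mathcal R(z)f\|,\qquad\kappa=\sup_{|z|\le R,\ \|f\|\le1}\mathcal E(z,f),$$
and suppose that $\kappa$ is small. The homogeneous system satisfies (17) and (18) without the terms $\mathbf 1$ and $1$. This forces $\|g\|\le C\kappa\|g\|$, so $g=0$ and then $y=0$. The full matrix is thus invertible for $|z|\le R$. Moreover (17) and (18) give $\|g\|\le C$ and
$$|u_0(z)-v(z)|\le C\big(\mathcal E(z,Bw)+\delta\kappa\big).\tag{19}$$
In case (i) we have $\kappa\le2\delta\Lambda$, and the claim follows.

In case (ii), note that $\Lambda\ge1$, and take $R=1+1/(2\Lambda)$ and $r=1-1/(2\Lambda)$. A Neumann series gives $\|\mathcal R(z)\|\le2\Lambda$ for $|z|\le R$. For $|z|=R$ and $y=\mathcal R(z)f$, identity (16) gives
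$$|\ell(y)|^2=\|y\|^2-R^{-2}\|y-f\|^2\le C\Lambda\|f\|^2 .$$
By the maximum principle, $\kappa\le C(\delta\sqrt\Lambda+\delta^2\Lambda)$, which is small.

The resolvent identity gives $\|\mathcal R(R\zeta)f\|\le3\|\mathcal R(r\zeta)f\|$ for $\zeta\in\mathbb T$. By Parseval's identity,
$$\sum_nR^{2n}\|\Sigma_\varepsilon^nf\|^2\le9\sum_nr^{2n}\|f\|^2\le18\Lambda\|f\|^2 .$$
Summation by parts and (16) then give
$$\sum_nR^{2n}|\ell(\Sigma_\varepsilon^nf)|^2\le\|f\|^2+(1-R^{-2})\,18\Lambda\|f\|^2\le C\|f\|^2 .$$
So the $L^2$ mean of (19) over $|z|=R$ is at most $C\delta$. Since $\sup_n(1+n)^sR^{-n}\le C_s\Lambda^s$, part (ii) follows. ∎

### 5.4 The focusing time

Set
$$t_*=\frac{\Omega}{\varepsilon\delta^2},\qquad\alpha=e^{i(\eta_0-\Omega/\varepsilon)}.$$
By (3), at time $t_*$ all $a$-phases of the cluster equal $\alpha$, and all its $b$-phases equal $\bar\alpha$.

We arrange the same for the background. Keeping its initial phases, we change each $a_j^2$ and each positive $b_k^2$ by at most $\pi/t_*$. Call the result $\tilde v$. For large $t_*$ it is a background, and $\tilde v\to v$ uniformly on $|z|\le R_0$ as $t_*\to\infty$.

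Attach the pattern to $\tilde v$. Any two values $x,y$ of the cluster satisfy
$$\frac{x+y}{|x-y|}=\frac{(x+y)^2}{|x^2-y^2|}\ge\frac4\varepsilon .$$
All other factors in the products $x_k$ of Lemma 5 are at least $1$. For large $N$ and $1/2<s<1$, that lemma gives
$$\rho(u(t_*))\le\tau_*:=4(m+N)\Big(\frac\varepsilon4\Big)^{2N-2},\qquad\|u(t_*)\|_{H^s}\ge c_s\,\delta\,\tau_*^{1/2-s}.\tag{20}$$

It remains to find patterns with small width and a good resolvent bound.

## 6. Two families of patterns

**Lemma 7.** *For large $N$ there is a pattern with $\Omega\asymp N\log N$ and $\|(1-z\Sigma_1)^{-1}\|\le CN\log N$ for $|z|\le1$.*

The proof follows the principle, going back to Haraux [8], that observability of a conservative system implies decay for the damped system.

*Proof.* Let $L=\lceil\log N\rceil$, and take
$$\eta_0=-2\pi LN,\qquad\xi_k=2\pi Lk,\qquad\eta_k=\xi_k+\frac\pi2+\frac{\pi k}N\quad(1\le k<N).$$
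For $k\ge1$,
$$w_k^2=\frac{\eta_k-\xi_k}{\eta_k-\eta_0}\prod_{l\ne0,k}\Big(1+\frac{\eta_l-\xi_l}{\eta_k-\eta_l}\Big)\asymp\frac1{NL},$$
because the fractions inside the product are at most $3/(4L|k-l|)$ in modulus. Similarly $w_0\asymp1$.

Since $e^{i\xi_j}=1$, we have $B^{-1/2}\Sigma_1B^{1/2}=GV$, where
$$G=B^{1/2}\sum_jA_j^{-1}e_je_j^{\mathsf T}B^{1/2}\ge0 .$$
Let $Y=(B^2+x^2)^{-1}$. The formula for the inverse of a compression reads
$$\sum_j\frac{e_je_j^{\mathsf T}}{A_j^2+x^2}=Y-\frac{Yww^{\mathsf T}Y}{w^{\mathsf T}Yw}.$$
Integrating in $x$, we get
$$D:=1-G=\frac2\pi\int_0^\infty\frac{B^{1/2}Yww^{\mathsf T}YB^{1/2}}{w^{\mathsf T}Yw}\,dx .$$
Thus $0\le D\le1$ and $D_{kk}\le Cw_k^2$. Also $D$ fixes $B^{-1/2}w$, since $G$ annihilates this vector.

Let $|z|=1$ and $(1-zGV)y_0=f$. Put $y=zVy_0$ and $E=(Dy|y)$. Then
$$E\le\|y\|^2-\|Gy\|^2\le2\|y\|\,\|f\| .$$
Write $d_k=|1-ze^{-i\eta_k}|$. The equation $y_0-y=f-Dy$ and the Cauchy–Schwarz inequality for $D$ give
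$$d_k|y_k|\le|f_k|+Cw_k\sqrt E,\qquad\Big|\sum_kB_k^{-1/2}w_ky_k\Big|\le\sqrt E.\tag{21}$$

Let $k_0$ minimize $d_k$, so that $d_k\ge\frac12|e^{-i\eta_k}-e^{-i\eta_{k_0}}|$ for all $k$. We have $e^{-i\eta_0}=1$, and the other points $e^{-i\eta_k}$ lie on the left half circle with angular spacing $\pi/N$. Hence
$$\min_{k\ne k_0}d_k\ge\frac cN,\qquad\sum_{k\ne k_0}\frac{w_k^2}{d_k}\le C,\qquad\sum_{k\ne k_0}\frac{w_k^2}{d_k^2}\le CN .$$
The first inequality in (21) now yields
$$\sum_{k\ne k_0}|y_k|^2\le C(N^2\|f\|^2+NE),\qquad\sum_{k\ne k_0}w_k|y_k|\le C(\sqrt N\|f\|+\sqrt E).$$
The second then yields $|y_{k_0}|^2\le CNL(N\|f\|^2+E)$. Altogether,
$$\|y\|^2\le CN^2L\|f\|^2+CNL\|y\|\,\|f\|,$$
so $\|y\|\le CNL\|f\|$. This proves the bound on $|z|=1$. Since $\Sigma_1$ is a contraction, the maximum principle extends it to the disc. ∎

For analytic data we need a resolvent bound in a fixed larger disc. We obtain it by making $\Sigma_0$ exactly nilpotent.

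**Lemma 8.** *For large $N$ there is a pattern with $1\le\Omega\le N^C$ and $\Sigma_0^N=0$.*

*Proof.* All constants in this proof are absolute.

*Step 1: a system of equations.* Let $x_j^0$ be the critical points of $\prod_{k=0}^{N-1}(x-k)$. For the pattern $(x_j^0,k)$, we have $w_k^2=1/N$. The equation $\sum_k(x_j^0-k)^{-1}=0$ implies $|x_j^0-k|\ge1/(2N)$, and hence $\nu_j\ge1/(2N)$.

Let $\zeta_k=e^{2\pi ik/N}$. Take a nearby pattern $(x_j,y_k)$, with vectors $w,e_j$, and independent angles $\phi_j,\theta_k$. Define
$$U=\Big(1+\sum_j(e^{i\phi_j}-1)e_je_j^{\mathsf T}\Big)\operatorname{diag}(\zeta_ke^{i\theta_k}),\qquad m_n=w^{\mathsf T}U^nw\quad(1\le n<N).$$
The matrix $U$ is unitary. If all $m_n$ vanish, then $w,Uw,\dots,U^{N-1}w$ is an orthonormal basis and $U^Nw\in\mathbb Cw$. In that case $(1-ww^{\mathsf T})U$ is nilpotent.

The vector $\mathbf m=(m_n)$ vanishes at the base point $(x,y,\phi,\theta)=(x^0,(k)_k,0,0)$. On the complex polydisc of radius $N^{-3}$ about this point, the entries of $w$ and $e_j$ are holomorphic and change by factors $1+O(1/N)$. Also $\|U\|\le1+O(N^{-2})$ there. So the $m_n$ are uniformly bounded. By Cauchy's estimates, the first and second derivatives of $\mathbf m$ are at most $N^C$ on the polydisc of half the radius.

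*Step 2: the differential.* Restrict to $x_j=x_j^0+h$ and $y_k=k$. We claim that the differential of $(h,\phi,\theta)\mapsto\mathbf m\in\mathbb C^{N-1}$ at $0$ has a real-linear right inverse $\mathcal Q$ with $\|\mathcal Q\|\le N^C$.

Let $\Phi=\sum\phi_je_je_j^{\mathsf T}$ and $Z=\Phi+\operatorname{diag}(\theta_k)$. The contribution of $(\phi,\theta)$ to $dm_n$ is
$$\frac iN\sum_{k,l}Z_{kl}\sum_{a=1}^n\zeta_k^{n-a}\zeta_l^a .$$
Put $c_{kl}=\cot(\pi(k-l)/N)$ for $k\ne l$, and $c_{kk}=0$. Summing the geometric series and using the symmetry of $Z$, we get
$$dm_n=\frac1N\sum_k\zeta_k^n(inP_k+Q_k),$$
$$P_k=\Phi_{kk}+\theta_k,\qquad Q_k=\sum_lc_{kl}\Phi_{kl}+Nh\,\partial_h(w_k^2).$$

Write $\hat P_n=\frac1N\sum_k\zeta_k^nP_k$, and likewise for $Q$. Any target $(\tau_n)\in\mathbb C^{N-1}$ is reached by the real vectors $P,Q$ defined by
$$\hat P_0=\hat Q_0=0,\qquad\hat P_n=\frac{\tau_n-\bar\tau_{N-n}}{iN},\qquad\hat Q_n=\tau_n-in\hat P_n .$$
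The vector $P$ can be prescribed through $\theta$. So it suffices to produce every real $Q$ with $\sum Q_k=0$ from $(h,\phi)$, with polynomial bounds.

Expanding (15) at infinity gives $\sum w_k^2=1$ and $\sum kw_k^2=\sum k-\sum x_j$. Therefore
$$\sum_k\partial_h(w_k^2)=0,\qquad\sum_kk\,\partial_h(w_k^2)=-(N-1).$$
By choosing $h$, we reduce to the case where $Q$ is orthogonal to all affine sequences.

By (15), for $k\ne l$,
$$\Phi_{kl}=\frac{F_k-F_l}{k-l},\qquad\text{where }\ F=N^{-1/2}\sum_j\phi_j\nu_je_j .$$
Every real $F$ with zero sum arises in this way, with $\|\phi\|\le2N^{3/2}\|F\|$. It remains to invert
$$(\mathcal LF)_k=\sum_{l\ne k}c_{kl}\frac{F_k-F_l}{k-l}$$
on the orthogonal complement of the affine sequences. The operator $\mathcal L$ is symmetric. It annihilates affine sequences because $\sum_lc_{kl}=0$.

Let $g_{kl}=(F_k-F_l)^2/(k-l)$. Both $c$ and $g$ are antisymmetric. Using $\sum_lc_{kl}=0$ and comparing the coefficients of each $g_{kl}$, we find
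$$(\mathcal LF|F)=\sum_{l<k}c_{kl}g_{kl}=\frac1N\sum_{i<j<k}(c_{ji}+c_{kj}+c_{ik})(g_{ji}+g_{kj}-g_{ki}).$$
The first bracket is the sum of the cotangents of the angles of a triangle, so it is at least $\sqrt3$. The second bracket is nonnegative by Cauchy–Schwarz. For three consecutive indices it equals $\frac12(F_{j+1}-2F_j+F_{j-1})^2$. Hence, for $F$ orthogonal to affine sequences,
$$(\mathcal LF|F)\ge\frac{\sqrt3}{2N}\sum_j(F_{j+1}-2F_j+F_{j-1})^2\ge cN^{-5}\|F\|^2 .$$
This proves the claim.

*Step 3: matching the angles with the pattern.* Let $L$ be a large integer. For $\tau\in\mathbb C^{N-1}$ with $\|\tau\|\le r$, put $(h,\phi,\theta)=\mathcal Q\tau$ and
$$\xi_j=2\pi\lfloor Lx_j^0\rfloor+2\pi Lh+\phi_j,\qquad\eta_k=2\pi Lk-\frac{2\pi k}N-\theta_k .$$
Then $(\xi_j,\eta_k)/(2\pi L)=(x_j^0+h,k)+O(1/L)$. Evaluate $\mathbf m$ at this rescaled pattern and at the angles $\phi,\theta$. By Steps 1 and 2, the result is a continuous function of $\tau$ satisfying
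$$\mathbf m(\tau)=\tau+O\big(N^C(r^2+L^{-1})\big).$$

Choose $r=N^{-C_1}$ and then $L=N^{C_2}$, with large integers $C_1,C_2$. The map $\tau\mapsto\tau-\mathbf m(\tau)$ sends the ball $\|\tau\|\le r$ into itself. By Brouwer's theorem, $\mathbf m$ has a zero. For the corresponding pattern,
$$\Sigma_0=e^{2\pi iLh}(1-ww^{\mathsf T})U$$
is nilpotent, and $\Omega\asymp LN$. ∎

## 7. Proof of the lower bounds

### Theorem A(b)

Take $R_0=2$. Fix a background $v$ and a number $\vartheta>0$. Use the pattern of Lemma 7, with
$$\varepsilon=1,\qquad\Lambda=CN\log N,\qquad\delta=\vartheta\Lambda^{-s},$$
and construct $u_0$ as in §5.4. Then $t_*\asymp\vartheta^{-2}(N\log N)^{2s+1}$.

Since $s>1/2$, we have $\delta^2\Lambda\to0$. Lemma 6(ii) gives
$$\limsup_{N\to\infty}\|u_0-v\|_{H^s}\le C\vartheta,$$
with $C$ independent of $\vartheta$. By (20), for every fixed $s'>1/2$ and all large $N$,
$$\log\|u(t_*)\|_{H^{s'}}\ge c_{s'}N\ge c_{s,s',\vartheta}\,\frac{t_*^{1/(2s+1)}}{\log t_*}.\tag{22}$$

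For each $n$, consider the set of $u_0\in H^s_+$ such that
$$\|u(t)\|_{H^s}>\exp\big(\omega(t)\,t^{1/(2s+1)}/\log t\big)\quad\text{for some }t>n.$$
It is open by continuity of the flow. It is dense by (22), because backgrounds are dense and $\vartheta$ is arbitrary. Baire's theorem concludes the proof. ∎

### Theorem B

For each $n$, consider the open set of $u_0\in C^\infty_+$ such that
$$\|u(t)\|_{H^{1/2+1/n}}>\exp\big(t^{\omega(t)}\big)\quad\text{for some }t>n.$$
Every nonempty open subset of $C^\infty_+$ contains all smooth functions in some $H^s$ ball centred at a background. Apply the preceding construction with this $s$. Since $t^{\omega(t)}=o(t^{1/(2s+1)}/\log t)$, estimate (22) shows that our set is dense. Baire's theorem applies again. ∎

### Theorem C(b)

Take $R_0=e^{\sigma+1}$, so that backgrounds are dense in $G_\sigma$. Fix a background $v$, let $\sigma<\sigma'<\sigma+1$, and put $R=e^{\sigma'}$. Use the pattern of Lemma 8, with
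$$\varepsilon=R^{-2N},\qquad\delta=N^{-2}R^{-N}.$$

Since $\Sigma_0$ is a contraction with $\Sigma_0^N=0$, we have $\|(1-z\Sigma_0)^{-1}\|\le NR^N$ for $|z|\le R$. Also $\|\Sigma_\varepsilon-\Sigma_0\|\le C\varepsilon$. For large $N$, Lemma 6(i) therefore applies with $\Lambda=2NR^N$, and $\delta\Lambda=2/N$. So the data $u_0$ of §5.4 converge to $v$ uniformly on $|z|\le R$, and hence in $G_\sigma$.

The focusing time and the bound in (20) satisfy
$$\log t_*=4\sigma'N+O(\log N),\qquad\log\frac1{\tau_*}=4\sigma'N^2+O(N),\qquad\log\frac1\delta=O(N).$$
In particular,
$$\frac{\log(1/\tau_*)}{\log^2t_*}\longrightarrow\frac1{4\sigma'}.$$

Let $0<\kappa<1/(4\sigma)$ and $1/2<s<1$ be rational, and let $n\ge2$. Consider the set of $u_0\in G_\sigma$ such that, for some $t>n$,
$$\rho(u(t))<\min\big(\sigma,\ e^{-\kappa\log^2t}\big)\qquad\text{and}\qquad\|u(t)\|_{H^s}>e^{(s-1/2)\kappa\log^2t}.$$
It is open by (14) and continuity of the flow. It is dense by (20), on choosing $\sigma'$ with $\kappa<1/(4\sigma')$.

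On the intersection of these countably many sets, the upper limits in Theorem C(b) are at least the stated values, for rational $s\in(1/2,1)$. This extends to all $s>1/2$, because
$$s\longmapsto\frac{\log\big(\|u\|_{H^s}/\|u\|_{H^{1/2}}\big)}{s-1/2}$$
is nondecreasing by Hölder's inequality, and the $H^{1/2}$ norm is conserved. The reverse inequalities are Theorem C(a). ∎

**Remark.** In the lower bounds, a sequence of times cannot be replaced by all large times for generic data. Indeed, generic smooth solutions return arbitrarily close to their initial datum along another sequence of times [5]. On the real line, by contrast, there are rational solutions whose Sobolev norms tend to infinity [9].
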